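\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}

\newcommand{\pf}{\noindent {\it Proof:} }
\newcommand{\epf}{\hfill $\Box$ \medskip}

\begin{document}

\title{\bf Perfect codes in the Johnson graphs and the dual Hahn polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $n,w$ denote integers with $n\geq 2w>0$, and let $J(n,w)$ denote the Johnson graph on the $w$-subsets of an $n$-set. A set of vertices is an {\it $e$-perfect code} whenever the balls of radius $e$ about its elements partition the vertex set. In 1973 Delsarte conjectured that every perfect code in a Johnson graph is trivial. We prove the following.
\begin{enumerate}
\item The conjecture holds for every radius $e\geq 2$.
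\item For $e=1$ the conjecture holds whenever $n\geq 2^{1600000}$.
\end{enumerate}
In particular the conjecture has at most finitely many counterexamples. The zeros of a dual Hahn polynomial give a factorization of the size of a ball. We show that this factorization forces more prime powers into a short interval than the interval can hold.
\end{abstract}

\section{Perfect codes}

Our subject is a problem about the Johnson graphs. Let $n,w$ denote integers with $n\geq 2w>0$, and abbreviate $z=n-w$. The vertices of the {\it Johnson graph} $J(n,w)$ are the $w$-subsets of a fixed $n$-set, and the distance between vertices $x,y$ is $\partial(x,y)=|x\setminus y|$. Complementation gives $J(n,w)\cong J(n,z)$, so the assumption $z\geq w$ costs nothing.

\begin{definition}\label{def:perfect}\rm \cite{Del}
Let $e$ denote a nonnegative integer. A set $C$ of vertices of $J(n,w)$ is an {\it $e$-perfect code} whenever each vertex is within distance $e$ of exactly one element of $C$. The elements of $C$ are its {\it codewords}. The code is {\it trivial} whenever $e=0$, or $|C|=1$, or $w=z=2e+1$ and $C$ consists of two complementary sets.
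\end{definition}

Delsarte \cite{Del} conjectured that there are no nontrivial perfect codes in the Johnson graphs. The problem belongs to the theory of $P$- and $Q$-polynomial association schemes. Such a scheme affords a Leonard system, and so a sequence of polynomials from the terminating branch of the Askey scheme \cite{BI}, \cite{Ter}. A perfect code forces all the zeros of an associated polynomial to be eigenvalues of the scheme \cite{Biggs}, \cite{Del}. This condition has settled the existence problem for the Hamming graphs when $e\geq 3$ \cite{Best}, \cite{Hong}, and for the classical $q$-analogues \cite{Chi}.

For the Johnson graphs the earlier results known to us are partial. Certain values of $n-2w$ are excluded in \cite{Ban}, \cite{Etz}, \cite{Ham}. Roos \cite{Roos} bounded $n$ in terms of $w$. Martin \cite{Mar} and Etzion \cite{Etz} found Steiner systems inside a perfect code. Etzion and Schwartz \cite{ES} exploited the fact that a perfect code is a design of high strength, and they excluded $e=3,7,8$. Gordon \cite{Gor} treated $e=1$. He showed that the size of a ball is squarefree and that each of its prime divisors has a power close to $n-w$, and he excluded $n\leq 2^{250}$ by computation.

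We will exclude every $e\geq 2$, and for $e=1$ we will bound $n$ by an absolute constant. Theorem \ref{thm:primes} below extends Gordon's observation to all $e$, and the idea of counting powers in a short interval is also his. We add two things. First, the zeros of the Lloyd polynomial show that many of the prime powers in question must be proper powers. Second, one of the primes is small, and so a lower bound for linear forms in two logarithms bounds the exponents of all the others. We do not settle the case $e=1$ completely; Remark \ref{rem:left} says what remains.

Throughout the paper $\log$ is the natural logarithm, and $e$ is always the radius of the code.

\section{An example}

The following trivial code shows the mechanism. Take $n=6$, $w=3$, $e=1$, and let $C$ consist of two complementary sets. A ball of radius $1$ has $10$ vertices. The eigenvalues of $J(6,3)$ are
\[
\theta_0=9,\qquad \theta_1=3,\qquad \theta_2=-1,\qquad \theta_3=-3 .
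\]
The Lloyd polynomial is $1+\lambda$, and it vanishes at $\theta_j$ for $j=2$. This gives the factorization $10=j(n+1-j)=2\cdot 5$. Each of the primes $2,5$ has a power in the interval $[z+1,\,n+1-j]=[4,5]$. The prime $2$ is at most $w$, so its power in this interval has to be a proper power.

We will see that every nontrivial perfect code behaves in this way. However, a nontrivial code needs many proper powers, and the interval is short.

\section{The polynomials $v_i$ and $L_i$}

In this section we collect some standard facts about $J(n,w)$; see \cite[Section 9.1]{BCN}, \cite{Del}. The graph is distance-regular, with intersection numbers and eigenvalues
\[
b_i=(w-i)(z-i),\qquad c_i=i^2,\qquad a_i=wz-b_i-c_i,\qquad \theta_i=(w-i)(z-i)-i
\]
for $0\leq i\leq w$. Note that
\begin{equation}\label{eq:theta}
\theta_0-\theta_j=j(n+1-j)\qquad (0\leq j\leq w).
\end{equation}
These scalars belong to a Leonard system of dual Hahn type. As in \cite[Section 13]{Ter}, define polynomials $v_0,\ldots,v_w$ by $v_{-1}=0$, $v_0=1$ and
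\begin{equation}\label{eq:rec}
\lambda v_i=c_{i+1}v_{i+1}+a_iv_i+b_{i-1}v_{i-1}\qquad (0\leq i\leq w-1).
\end{equation}
Then $v_i(\theta_0)=\binom wi\binom zi$. Moreover $v_i(A)$ is the distance-$i$ matrix of $J(n,w)$, where $A$ is the adjacency matrix.

Let $V$ denote the space of real functions on the vertices, and let $E_j$ denote the primitive idempotent of $A$ for $\theta_j$. For $0\leq t\leq w$ the space $E_0V+\cdots+E_tV$ is spanned by the characteristic vectors of the sets $\{x\,|\,T\subseteq x\}$ with $|T|\leq t$.

\begin{definition}\label{def:L}\rm
For $0\leq i\leq w$ put $L_i=v_0+v_1+\cdots+v_i$. For $1\leq e\leq w$ we call $L_e$ the {\it Lloyd polynomial}. It has degree $e$ and leading coefficient $(e!)^{-2}$. The number of vertices in a ball of radius $e$ is
\[
S=L_e(\theta_0)=\sum_{i=0}^e\binom wi\binom zi .
\]
\end{definition}

\begin{lemma}\label{lem:zeros}
Each zero of $L_e$ is real and at most $2(e-1)n$.
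\end{lemma}
\pf Summing (\ref{eq:rec}) gives
\[
\lambda L_i=c_{i+1}L_{i+1}+(wz-b_i-c_{i+1})L_i+b_iL_{i-1}\qquad (0\leq i\leq e-1),
\]
where $L_{-1}=0$. Therefore the zeros of $L_e$ are eigenvalues of a symmetric tridiagonal matrix with rows $0,\ldots,e-1$. Its $ii$ entry is $i(n-i)-(i+1)^2\leq in$, and its $i-1,i$ entry is $\sqrt{b_ic_i}\leq in/2$. The sum of row $i$ is at most $(2i+\frac12)n$ for $i\leq e-2$, and at most $\frac32(e-1)n$ for $i=e-1$. The result follows by Gershgorin's theorem.
\epf

\section{Some Steiner systems}

From now through Section 10, $C$ denotes a nontrivial $e$-perfect code in $J(n,w)$. Distinct codewords are at distance at least $2e+1$, so $w\geq 2e+1$. Also $|C|\,S=\binom nw$.

The first two lemmas of this section are known \cite{Etz}, \cite{ES}, \cite{Mar}, \cite{Roos}; we include the short proofs. A Steiner system $S(t,k,v)$ is a family of $k$-subsets (blocks) of a $v$-set such that each $t$-subset lies in exactly one block.

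\begin{lemma}\label{lem:steiner}
There exist Steiner systems $S(e+1,2e+1,w)$ and $S(e+1,2e+1,z)$. For $1\leq h\leq e+1$,
\begin{equation}\label{eq:div}
(e+1)(e+2)\cdots(e+h)\quad\mbox{divides}\quad (w-e)(w-e+1)\cdots(w-e+h-1),
\end{equation}
and the same holds with $z$ in place of $w$.
\end{lemma}
\pf Fix a codeword $x$ and an $(e+1)$-set $T'$ disjoint from $x$. For an $(e+1)$-subset $T$ of $x$, the vertex $(x\setminus T)\cup T'$ is at distance $e+1$ from $x$. A codeword $y$ is within distance $e$ of this vertex if and only if $\partial(x,y)=2e+1$, $T\subseteq x\setminus y$ and $T'\subseteq y\setminus x$. Hence the sets $x\setminus y$, where $y\in C$, $\partial(x,y)=2e+1$ and $T'\subseteq y$, form an $S(e+1,2e+1,w)$. To get (\ref{eq:div}), count the blocks through $e+1-h$ given points. For the assertions about $z$, interchange the roles of $T$ and $T'$.
\epf

\begin{lemma}\label{lem:roos}
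The following (i)--(iii) hold.
\begin{enumerate}
\item[\rm (i)] $ez\leq (e+1)w-2e-1$.
\item[\rm (ii)] If the inequality in (i) is strict, then $(e+1)(e+2)$ divides $(z+1)(z+2)$.
\item[\rm (iii)] $w>2e+1$, and $(e+1)(e+2)$ divides $(w+1)(w+2)$.
\end{enumerate}
\end{lemma}
\pf (i) For a $(w-2)$-set $X$ let $f(X)$ denote the number of codewords $y$ with $|X\setminus y|\leq e-1$. Two such codewords would be at distance at most $2e$, so $f(X)\leq 1$. The average value of $f$ is $F/S$, where
\[
F=\frac{(z+1)(z+2)}{w(w-1)}\sum_{i=0}^{e-1}\binom w{i+2}\binom zi .
\]
By induction on $e$,
\[
S-F=\binom ze\binom{w-2}{e-1}\frac{(e+1)w-ez-2e-1}{e(e+1)} .
\]
Since $F\leq S$ we get (i).

\noindent (ii) Here $F<S$, so there exists $X$ with $f(X)=0$. A vertex $x\supseteq X$ is within distance $e$ of a codeword $y$ if and only if $|X\setminus y|=e$ and $x\setminus X\subseteq y$. Hence the sets $y\setminus X$, where $y\in C$ and $|X\setminus y|=e$, form an $S(2,e+2,z+2)$. Now count its blocks.

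\noindent (iii) If $w=2e+1$ then $z=w$ by (i), and $C$ is trivial. So $w>2e+1$, and therefore $ew<(e+1)z-2e-1$. The proof of (ii) did not use $z\geq w$, so we may apply it to the complements of the codewords.
\epf

\begin{lemma}\label{lem:low}
The following (i)--(iv) hold.
\begin{enumerate}
\item[\rm (i)] If $e=2$ then $w\equiv 2 \pmod{12}$ and $w\geq 26$.
\item[\rm (ii)] If $e=3$ then $w=23$ or $w\geq 43$.
\item[\rm (iii)] If $e=4$ then $w\geq 64$.
\item[\rm (iv)] If $e\geq 4$ then $w\geq e+\frac32(e+1)(e+2)$. If in addition $4\nmid e$, then $w\geq e+2(e+1)(e+2)$.
\end{enumerate}
\end{lemma}
\pf Assume $e\geq 2$. By (\ref{eq:div}) and Lemma \ref{lem:roos}(iii) we have $w=e+(e+1)m$ for an integer $m\geq 2$. By (\ref{eq:div}) with $h=2$, the integer $e+2$ divides $m(m-1)$. By Lemma \ref{lem:roos}(iii) it divides $m(m+1)$. Hence it divides $2m$. If it does not divide $m$, then $m$ is an odd multiple of $(e+2)/2$ and $m-1$ is even, so $4\mid e$.

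The blocks of $S(e+1,2e+1,w)$ through $e-1$ given points yield an $S(2,e+2,w-e+1)$. This system has more than one block, and each point lies on $m$ blocks. A point outside a block is joined to the points of that block by distinct blocks, so $m\geq e+2$.

Suppose $m=e+2$. Then (\ref{eq:div}) with $h=3$ says that $e+3$ divides $12$, so $e=3$ or $e=9$. For $e=9$, (\ref{eq:div}) fails at $h=4$, since $13$ does not divide $110\cdot111\cdot112\cdot113$. Therefore $m>e+2$ unless $(e,w)=(3,23)$. This gives (i), (ii), (iv). For $e=4$ the value $m=9$ is excluded by (\ref{eq:div}) with $h=3$, so $m\geq 12$. This gives (iii).
\epf

\section{The scalars $j_i$, $u$, $N$}

Let $\chi\in V$ denote the characteristic vector of $C$, and let $\bf 1$ denote the all-ones vector. The following is Lloyd's theorem \cite{Biggs}, \cite{Del}, together with the value of $L_e$ at $\theta_0$.

\begin{theorem}\label{thm:lloyd}
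There are exactly $e$ integers $j$ $(1\leq j\leq w)$ such that $E_j\chi\neq 0$. Call them $j_1<\cdots<j_e$. Then $\theta_{j_1},\ldots,\theta_{j_e}$ are the zeros of $L_e$, and
\begin{equation}\label{eq:fact}
(e!)^2S=\prod_{i=1}^e j_i(n+1-j_i).
\end{equation}
\end{theorem}
\pf The vectors $v_i(A)\chi$ $(0\leq i\leq e)$ are characteristic vectors of disjoint nonempty sets, so they are linearly independent. They lie in the span of the vectors $E_j\chi$, so at least $e+1$ of the latter are nonzero. Since $C$ is perfect we have $L_e(A)\chi={\bf 1}$. Hence $L_e(\theta_j)=0$ whenever $j\geq 1$ and $E_j\chi\neq0$. The polynomial $L_e$ has degree $e$, so the first two assertions follow. Now $L_e=(e!)^{-2}\prod_i(\lambda-\theta_{j_i})$. Evaluate this at $\theta_0$ using (\ref{eq:theta}).
\epf

\begin{definition}\rm
We define $u=w-j_1$ and $N=n+1-j_1=z+1+u$.
\end{definition}

\begin{lemma}\label{lem:binom}
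$S$ divides $\binom Nk$ for $u<k\leq w$.
\end{lemma}
\pf We have $0\leq w-k\leq j_1-1$. Pick disjoint sets $T,T'$ with $|T|=w-k$ and $|T|+|T'|=j_1-1$. There are $\binom Nk$ vertices that contain $T$ and are disjoint from $T'$. By inclusion and exclusion, their characteristic vector $\xi$ lies in $E_0V+\cdots+E_{j_1-1}V$. Therefore the inner product of $\xi$ and $\chi$ is equal to that of $\xi$ and $E_0\chi=S^{-1}{\bf 1}$. So $S^{-1}\binom Nk$ is an integer.
\epf

Next we show that $u$ is small. From the formula for $\theta_j$,
\begin{equation}\label{eq:u}
\theta_{j_1}=u(u+z-w+1)-w .
\end{equation}

\begin{lemma}\label{lem:u}
$u^2\leq(4e-3)w$.
\end{lemma}
\pf By (\ref{eq:u}) and Lemma \ref{lem:zeros},
\[
u^2+u(z-w)\leq(4e-3)w+(2e-2)(z-w).
\]
This gives the result if $u\geq 2e-2$. Otherwise $u^2<(2e-2)^2\leq(4e-3)w$, since $w>e$.
\epf

\begin{lemma}\label{lem:e1}
Assume $e=1$ and put $t=u+z-w$. Then $1\leq u\leq t$ and
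\[
w=u(t+1)+1,\quad z=(u+1)t+1,\quad j_1=ut+1,\quad N=(u+1)(t+1)+1 .
\]
\end{lemma}
\pf Here $L_1=1+\lambda$, so $\theta_{j_1}=-1$. Now use (\ref{eq:u}) and $w>1$.
\epf

\begin{lemma}\label{lem:range}
Assume $(e,w)\neq(3,23)$. Then $3u<N<2w$. If $e\geq 2$ then $2u\leq w$.
\end{lemma}
\pf For $e=1$ this follows from Lemma \ref{lem:e1}. Assume $e\geq 2$. Lemma \ref{lem:low} gives $w\geq 16e-12$; for $e\geq 5$ this is because
\[
e+\textstyle\frac32(e+1)(e+2)-(16e-12)=\frac32(e-2)(e-5).
\]
So $2u\leq w$ by Lemma \ref{lem:u}, and hence $N>3u$. By Lemma \ref{lem:roos}(i) we have $z\leq(3w-5)/2$, so $N<2w$.
\epf

\section{The prime divisors of $S$}

We will use Kummer's theorem in the following form. For a prime $p$ and $0\leq k\leq N$, the exponent of $p$ in $\binom Nk$ is the number of integers $i\geq1$ such that $(k \bmod p^i)>(N\bmod p^i)$.

\begin{theorem}\label{thm:primes}
Assume $(e,w)\neq(3,23)$. Then $S$ is squarefree, and each prime divisor of $S$ has a power in the interval $[z+1,N]$.
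\end{theorem}
\pf Since $N<2w$ and $\binom Nk=\binom N{N-k}$, Lemma \ref{lem:binom} shows that $S$ divides $\binom Nk$ whenever $u<k<N-u$. Each positive integer $Q<N-u$ has a multiple $k$ in this range. Indeed, if $Q>u$ take $k=Q$. Otherwise take the least multiple of $Q$ that exceeds $u$; it is at most $2u<N-u$.

Let $p$ denote a prime divisor of $S$. Then $p\leq N$, so $p^s\leq N<p^{s+1}$ for some $s\geq1$. If $p^s<N-u$, we can choose $k$ divisible by $p^s$. Then $p$ does not divide $\binom Nk$ by Kummer's theorem, a contradiction. Therefore $p^s\geq N-u=z+1$.

We have $p^{s-1}\leq N/2<N-u$, so we can choose $k$ divisible by $p^{s-1}$. By Kummer's theorem $p^2$ does not divide $\binom Nk$. Therefore $p^2$ does not divide $S$.
\epf

The next lemma supplies a small prime divisor.

\begin{lemma}\label{lem:small}
Each prime divisor $q$ of $e+1$ divides $S$.
\end{lemma}
\pf By (\ref{eq:div}) we have $w\equiv z\equiv-1\pmod q$. Write $i=qh+r$ with $0\leq r<q$. By Lucas' theorem,
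\[
\binom wi\binom zi\equiv\binom{\lfloor w/q\rfloor}h\binom{\lfloor z/q\rfloor}h \pmod q .
\]
The right side does not depend on $r$. As $i$ runs over $0,\ldots,e$, each value of $h$ that occurs does so $q$ times.
\epf

\begin{definition}\label{def:M}\rm
Assume $(e,w)\neq(3,23)$. For a prime divisor $p$ of $S$, let $s(p)$ denote the integer such that $z+1\leq p^{s(p)}\leq N$. It is unique since $N<2z$. Let $M$ denote the product of those prime divisors of $S$ that are at most $w$. Note that $s(p)\geq2$ whenever $p$ divides $M$.
\end{definition}

For any two prime divisors $p,q$ of $S$ we have
\begin{equation}\label{eq:close}
|s(p)\log p-s(q)\log q|\leq \log\frac N{z+1}\leq \frac u{z+1}.
\end{equation}

\begin{theorem}\label{thm:Mlow}
Assume $e\geq2$ and $(e,w)\neq(3,23)$. Then $(w/2)^e\leq(e!)^2M$.
\end{theorem}
\pf The prime factors of $S/M$ exceed $w$, so $S/M$ is coprime to $j_1\cdots j_e$. By (\ref{eq:fact}), $j_1\cdots j_e$ divides $(e!)^2M$. By Lemma \ref{lem:range} each $j_i$ is at least $w-u\geq w/2$.
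\epf

\section{Prime powers in a short interval}

Our next goal is an upper bound for $M$. We need two results from number theory. The first is the case of rational integers, with $m=10$, in \cite[Corollary 2]{Lau}.

\begin{theorem}\label{thm:lau} {\rm \cite{Lau}}
Let $p,q$ denote distinct primes and let $r,s$ denote positive integers. Put $H_p=\max\{1,\log p\}$ and $H_q=\max\{1,\log q\}$. Then
\[
\log|s\log p-r\log q|\geq-25.2\,H_pH_q\Bigl(\max\Bigl\{\log\Bigl(\frac r{H_p}+\frac s{H_q}\Bigr)+0.38,\;10\Bigr\}\Bigr)^2 .
\]
\end{theorem}

The second concerns the primes up to a bound $B>2$. Let $g(B)$ denote the sum of the reciprocals of the odd primes $\ell\leq B$. By Rosser and Schoenfeld \cite[(3.20), (3.35)]{RS},
\begin{equation}\label{eq:RS}
g(B)<\log\log B-0.2385+\frac1{\log^2B},\qquad
\mathrm{lcm}(1,\ldots,\lfloor B\rfloor)<\exp(1.039B).
\end{equation}

\begin{lemma}\label{lem:baker}
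Let $p,q$ denote distinct primes with $p$ odd. Let $r\geq 1$ and $s\geq2$ denote integers, and let $\gamma\geq\frac13$. Assume $|s\log p-r\log q|\leq p^{-\gamma s}$. Then
\[
s\leq 25.2\,\gamma^{-1}H_q\bigl(\max\{\log s+1.48,\;10\}\bigr)^2 .
\]
\end{lemma}
\pf We have $H_p=\log p$ and $p^{-\gamma s}<\frac12$. So $r/H_p\leq(s+\frac12)/\log2$, and $r/H_p+s/H_q\leq3s$. Now apply Theorem \ref{thm:lau} and divide by $\gamma\log p$.
\epf

\begin{lemma}\label{lem:exp}
Assume $e\geq2$, $(e,w)\neq(3,23)$ and $2w\geq512e^3$. Let $q$ denote a prime divisor of $S$, and let $p\neq q$ denote an odd prime divisor of $M$. Then
\[
s(p)\leq75.6\,H_q\bigl(\max\{\log s(p)+1.48,\;10\}\bigr)^2 .
\]
\end{lemma}
\pf By Lemma \ref{lem:u} and since $p^{s(p)}\leq N<2w$,
\[
\frac u{z+1}<\sqrt{\frac{8e}{2w}}\leq(2w)^{-1/3}<p^{-s(p)/3}.
\]
Apply Lemma \ref{lem:baker} with $\gamma=\frac13$, using (\ref{eq:close}).
\epf

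\begin{lemma}\label{lem:count}
Assume $e\geq4$. Put $\kappa=\frac12\lceil\sqrt e/2\rceil$ if $e<100$, and $\kappa=0.35\sqrt e$ if $e\geq100$. Let $\mathcal P$ denote a set of odd prime divisors of $M$ such that $s(p)\leq B$ for all $p\in\mathcal P$. Then
\[
\prod_{p\in\mathcal P}p\leq(2w)^{\kappa+g(B)}.
\]
\end{lemma}
\pf For a prime $\ell\leq B$, let $n_\ell$ denote the number of $p\in\mathcal P$ such that $\ell$ divides $s(p)$. Each such $p$ is at most $(2w)^{1/\ell}$. Every $s(p)$ has a prime divisor, so it suffices to show $\sum_\ell n_\ell/\ell\leq\kappa+g(B)$.

The numbers $p^{s(p)/\ell}$ are $n_\ell$ distinct odd integers in the interval $[(z+1)^{1/\ell},N^{1/\ell}]$. This interval has length at most $u\,\ell^{-1}w^{1/\ell-1}$. We have $u<2\sqrt{ew}$ by Lemma \ref{lem:u}, and $w>e^2$ by Lemma \ref{lem:low}. So the length is less than $\sqrt e$ for $\ell=2$, and less than $2e^{1/6}/\ell$ for $\ell\geq3$. Hence
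\[
n_2\leq\lceil\sqrt e/2\rceil,\qquad\qquad n_\ell\leq1+\lfloor e^{1/6}/\ell\rfloor\quad(\ell\geq3).
\]
If $e<100$ then $n_\ell\leq1$ for $\ell\geq3$, and we are done. If $e\geq100$ then $n_2/2\leq0.3\sqrt e$, and
\[
e^{1/6}\sum_{\ell\geq3}\ell^{-2}<0.21e^{1/6}<0.05\sqrt e .
\]
The result follows.
\epf

\section{The case $e\geq4$}

In this section we assume $e\geq4$, and we compare the two bounds on $M$. Suppose $M\leq K(2w)^\sigma$ for some real numbers $K$ and $\sigma<e$. By Theorem \ref{thm:Mlow} and since $e!\leq((e+1)/2)^e$,
\begin{equation}\label{eq:main}
(2w)^{e-\sigma}\leq K\,4^e(e!)^2\leq K(e+1)^{2e}.
\end{equation}
Lemma \ref{lem:low}(iv) gives $2w>3(e+1)^2$, so (\ref{eq:main}) implies
\begin{equation}\label{eq:main2}
3^e<K\bigl(3(e+1)^2\bigr)^\sigma .
\end{equation}

\begin{lemma}\label{lem:finite}
We have $e<100$ and $2w<3^{29}$.
\end{lemma}
\pf Fix a prime divisor $q$ of $e+1$. It divides $S$ by Lemma \ref{lem:small}. Put $B=55000$ if $e<100$, and $B=e^3$ if $e\geq100$.

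We claim $s(p)\leq B$ for each odd prime divisor $p\neq q$ of $M$. This is clear if $2w<512e^3$, since $3^{s(p)}<2w$. Otherwise Lemma \ref{lem:exp} applies, with $H_q\leq\log(e+1)$. The claim follows because $s/(\log s+1.48)^2$ is increasing for $s\geq B$, and $B>75.6\log(e+1)(\log B+1.48)^2$.

Apply Lemma \ref{lem:count} to the prime divisors of $M$ other than $2$ and $q$. We find that (\ref{eq:main}), (\ref{eq:main2}) hold with $K=2(e+1)$ and any $\sigma$ such that $\kappa+g(B)\leq\sigma<e$.

Assume $e\geq100$. By (\ref{eq:RS}) we have $g(B)<0.25\sqrt e$, so we may take $\sigma=0.6\sqrt e$. Now (\ref{eq:main2}) gives
\[
e\log3<\log(2e+2)+0.6\sqrt e\,\log\bigl(3(e+1)^2\bigr).
\]
For $e=100$ the left side exceeds $109$ and the right side is less than $68$. The right side divided by $e$ is decreasing in $e$. So we have a contradiction, and $e<100$.

Now $g(B)<2.161$ by (\ref{eq:RS}). We have $\kappa=\frac12$ for $e=4$, $\kappa=1$ for $5\leq e\leq16$, and $\kappa\leq\frac52$ for $17\leq e<100$. So we may take $\sigma=2e/3$. By (\ref{eq:main}),
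\[
2w\leq(e+1)^6(2e+2)^{3/e}<6\cdot10^{12}<3^{29}.
\]
\epf

\begin{theorem}\label{thm:e4}
There is no nontrivial $e$-perfect code in a Johnson graph for $e\geq4$.
\end{theorem}
\pf By Lemma \ref{lem:finite}, $s(p)\leq28$ for every odd prime divisor $p$ of $M$. We have $g(28)=0.9989\ldots<1$. By Lemma \ref{lem:count}, the inequalities (\ref{eq:main}), (\ref{eq:main2}) hold with $K=2$ and $\sigma=\kappa+1$.

On the ranges $12\leq e\leq16$, $17\leq e\leq36$, $37\leq e\leq64$, $65\leq e\leq99$ the value of $\sigma$ is $2,\frac52,3,\frac72$ respectively. On each range (\ref{eq:main2}) fails at the first value of $e$; the closest case is $3^{12}=531441>514098=2\cdot507^2$. On each range the ratio of the left side of (\ref{eq:main2}) to the right side is increasing. Therefore $e\leq11$.

For $4\leq e\leq11$ the following table gives the lower bound on $w$ from Lemma \ref{lem:low}, and the upper bound on $w$ from the first inequality in (\ref{eq:main}).
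\begin{center}
\begin{tabular}{c|cccccccc}
$e$ & 4 & 5 & 6 & 7 & 8 & 9 & 10 & 11\\ \hline
lower bound & 64 & 89 & 118 & 151 & 143 & 229 & 274 & 323\\
upper bound & 77 & 154 & 127 & 121 & 122 & 127 & 134 & 143
\end{tabular}
\end{center}
So $e\leq6$ and $N<2w\leq308$. Now $s(p)\leq5$ for every odd prime divisor $p$ of $M$, and we may take $\sigma=\kappa+g(5)=\kappa+\frac8{15}$. For $e=4,5,6$ the first inequality in (\ref{eq:main}) then gives $w\leq34,\,71,\,71$ respectively. These contradict the lower bounds.
\epf

\section{The cases $e=3$ and $e=2$}

The next result is due to Etzion and Schwartz \cite{ES}. We give a proof in our setting.

\begin{theorem}\label{thm:e3} {\rm \cite{ES}}
There is no nontrivial $3$-perfect code in a Johnson graph.
\end{theorem}
\pf By (\ref{eq:div}) we have $w\equiv z\equiv3\pmod4$. So $1+wz\equiv2\pmod4$. Moreover
\[
\binom w2\binom z2+\binom w3\binom z3=\binom w2\binom z2\Bigl(1+\frac{(w-2)(z-2)}9\Bigr)\equiv2\pmod4 .
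\]
Hence $4$ divides $S$. By Theorem \ref{thm:primes} we must have $w=23$. In this case $z\leq28$ by Lemma \ref{lem:roos}(i) and $u\leq14$ by Lemma \ref{lem:u}, so $N\leq43$. By Lemma \ref{lem:binom}, $4$ divides $\binom N{16}$. This contradicts Kummer's theorem.
\epf

\begin{theorem}\label{thm:e2}
There is no nontrivial $2$-perfect code in a Johnson graph.
\end{theorem}
\pf By Lemma \ref{lem:low}(i), $w\equiv2\pmod4$ and $w\geq26$. Since $w$ is even, the inequality $2z\leq3w-5$ is strict. So $4$ divides $(z+1)(z+2)$ by Lemma \ref{lem:roos}(ii). It also divides $(z-2)(z-1)$ by (\ref{eq:div}). Therefore $z\equiv2\pmod4$, and $S=1+wz+\binom w2\binom z2$ is even. By Lemma \ref{lem:small}, $3$ divides $S$.

Put $r=s(2)$ and $s=s(3)$. Both $2^r$ and $3^s$ lie in $[z+1,N]$, and $u^2\leq5w$. So
\begin{equation}\label{eq:23}
(2^r-3^s)^2<5\min\{2^r,3^s\},\qquad\qquad\min\{2^r,3^s\}\geq27 .
\end{equation}

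We show $r\leq32$. This is clear if $2w<4096$. Otherwise Lemma \ref{lem:exp}, with $q=2$ and $p=3$, gives $s<9000$. The fractions $1054/665$ and $24727/15601$ are consecutive convergents of $\log3/\log2$. Since $s<15601$,
\[
|s\log3-r\log2|\geq|665\log3-1054\log2|>4\cdot10^{-5}.
\]
By (\ref{eq:close}) the left side is less than $\sqrt{5/w}$. So $2^r<2w<6.25\cdot10^9$, and $r\leq32$.

Inspecting these powers of $2$, we find that (\ref{eq:23}) holds only when $(2^r,3^s)$ is $(32,27)$, $(64,81)$ or $(256,243)$. In these cases $u\leq11,\,17,\,34$, and the interval $[z+1,N]$ is contained in $[27,38]$, $[64,81]$, $[222,277]$ respectively. None of these intervals contains a proper power of a prime $p\geq5$. Hence $M=6$. Theorem \ref{thm:Mlow} now gives $w^2\leq96$, a contradiction.
\epf

\section{The case $e=1$}

In this section we assume $e=1$. Here the counting argument of Section 8 is not enough, and we use the exact value of $j_1$. We adopt the notation of Lemma \ref{lem:e1} and abbreviate $j=j_1$, so that $S=jN$. By Lemma \ref{lem:small}, $S$ is even; put $r=s(2)$. By Theorem \ref{thm:primes} we may write $j=2^\varepsilon P$, where $\varepsilon\in\{0,1\}$ and $P$ is odd and squarefree. Since $j\leq w$, each prime divisor of $j$ divides $M$. Define
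\[
\sigma=\sum_{p\mid P}\frac1{s(p)},\qquad\qquad\eta=\frac u{z+1},
\]
where the sum is over primes. By Lemma \ref{lem:e1} we have $z+1>(u+1)t\geq u(u+1)$. Therefore $u^2N\leq(z+1)(u^2+u)<(z+1)^2$, and
\begin{equation}\label{eq:eta}
\eta<\frac1{u+1},\qquad\qquad\eta<N^{-1/2}.
\end{equation}

\begin{lemma}\label{lem:smooth}
We have $u\geq2$. Moreover each prime divisor of $j$ is less than $u^2+u$.
\end{lemma}
\pf Suppose $u=1$. Then $N=2j+1$, and each prime divisor of $j$ has a power in $\{2j,2j+1\}$. So $j$ is a power of $2$. Since $j$ is squarefree we get $j=2$ and $w=3$, contradicting Lemma \ref{lem:roos}(iii).

By Lemma \ref{lem:e1}, $uN-(u+1)j=u^2+u-1$. Let $p$ denote a prime divisor of $j$, and write $p^{s(p)}=N-h$ with $0\leq h\leq u$. Then $p$ divides $u^2+u-1-uh$. This integer is positive and less than $u^2+u$.
\epf

\begin{lemma}\label{lem:coprime}
The integers $s(p)$, where $p$ runs over the prime divisors of $P$, are pairwise coprime and less than $5100$.
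\end{lemma}
\pf For $\ell\geq2$, two distinct $\ell$th powers that are at least $z+1$ differ by at least $2\sqrt{z+1}$. This exceeds $u$, so the $s(p)$ are pairwise coprime. By (\ref{eq:close}) and (\ref{eq:eta}) we may apply Lemma \ref{lem:baker} with $q=2$ and $\gamma=\frac12$. We get $s(p)\leq50.4(\max\{\log s(p)+1.48,10\})^2$, and this implies $s(p)<5100$.
\epf

\begin{lemma}\label{lem:ubound}
$u<\exp(5301)$.
\end{lemma}
\pf We have $(z+1)^\sigma\leq P<z+1$, so $\sigma<1$. Divide (\ref{eq:close}), with $q=2$, by $s(p)$ and sum over the prime divisors $p$ of $P$. Using (\ref{eq:eta}) we get
\begin{equation}\label{eq:P}
|\log P-r\sigma\log2|\leq\sigma\eta<\frac1{u+1}.
\end{equation}
By Lemma \ref{lem:e1} and since $2\leq u\leq t$,
\begin{equation}\label{eq:ratio}
1+\frac1u<\frac{z+1}j\leq\frac{2^r}j\leq\frac Nj\leq1+\frac3u .
\end{equation}
Therefore $1/(u+1)<\log(2^r/j)<3/u$. Consider the rational number $R=r-\varepsilon-r\sigma$. We have
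\[
R\log2=\log(2^r/j)+(\log P-r\sigma\log2).
\]
By this and (\ref{eq:P}), $0<R\log2<4/u$. By Lemma \ref{lem:coprime} the denominator of $R$ divides $Q=\mathrm{lcm}(1,\ldots,5100)$, so $R\geq1/Q$. Hence $u<6Q$, and the result follows from (\ref{eq:RS}).
\epf

\begin{theorem}\label{thm:e1}
If $J(n,w)$ has a nontrivial $1$-perfect code, then $n<2^{1600000}$.
\end{theorem}
\pf First assume $s(p)\leq99$ for some prime divisor $p$ of $P$. By Lemmas \ref{lem:smooth} and \ref{lem:ubound} we have $p<\exp(10603)$. So
\[
n\leq2z<2p^{s(p)}<2\exp(99\cdot10603)<2^{1600000}.
\]

Next assume $s(p)\geq100$ for every prime divisor $p$ of $P$. Choose a prime divisor of each $s(p)$. By Lemma \ref{lem:coprime} the chosen primes are distinct and less than $5100$. At most $25$ of them are less than $100$. We have $g(100)>1.30$, and $g(5100)<1.92$ by (\ref{eq:RS}). So
\[
\sigma\leq\frac{25}{100}+g(5100)-g(100)<0.87 .
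\]
By (\ref{eq:ratio}), $N/5\leq j/2\leq P\leq N^\sigma$. Hence $N^{0.13}\leq5$, and $n<2N<10^6$.
\epf

\section{Delsarte's conjecture}

Combining Theorems \ref{thm:e4}, \ref{thm:e3}, \ref{thm:e2} and \ref{thm:e1}, we obtain our main result.

\begin{theorem}\label{thm:main}
Assume the Johnson graph $J(n,w)$ has a nontrivial $e$-perfect code. Then $e=1$ and $n<2^{1600000}$. In particular, Delsarte's conjecture holds for every radius $e\geq2$, and there are at most finitely many nontrivial perfect codes in all the Johnson graphs together.
\end{theorem}

\begin{remark}\label{rem:left}\rm
By Theorem \ref{thm:main} and \cite{Gor}, the conjecture is now open only for $e=1$ and $2^{250}<n<2^{1600000}$. This range can be examined without searching for codes. By Section 10, a counterexample yields an integer $r\leq1600000$ and a set of odd primes $p$ with the following properties.
\begin{enumerate}
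\item Each $p$ has a power $p^s$ with $2\leq s<5100$ and $|p^s-2^r|<2^{r/2}$.
\item The exponents $s$ are pairwise coprime.
\item The product of the primes $p$ is at least $2^r/5$.
\end{enumerate}
For given $r$ and $s$, the prime $p$ must be one of the two integers nearest to $2^{r/s}$. So it would suffice to check that no such set exists for $248\leq r\leq1600000$. We have not carried out this computation.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ban} E.~Bannai. Codes in bipartite distance-regular graphs. {\it J. London Math. Soc. (2)} {\bf 16} (1977) 197--202.

\bibitem{BI} E.~Bannai and T.~Ito. {\it Algebraic Combinatorics I: Association Schemes}. Benjamin/Cummings, Menlo Park, 1984.

\bibitem{Best} M.~R. Best. Perfect codes hardly exist. {\it IEEE Trans. Inform. Theory} {\bf 29} (1983) 349--351.

\bibitem{Biggs} N.~Biggs. Perfect codes in graphs. {\it J. Combin. Theory Ser. B} {\bf 15} (1973) 289--296.

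\bibitem{BCN} A.~E. Brouwer, A.~M. Cohen and A.~Neumaier. {\it Distance-Regular Graphs}. Springer, Berlin, 1989.

\bibitem{Chi} L.~Chihara. On the zeros of the Askey-Wilson polynomials, with applications to coding theory. {\it SIAM J. Math. Anal.} {\bf 18} (1987) 191--207.

\bibitem{Del} P.~Delsarte. An algebraic approach to the association schemes of coding theory. {\it Philips Res. Rep. Suppl.} {\bf 10} (1973).

\bibitem{Etz} T.~Etzion. On the nonexistence of perfect codes in the Johnson scheme. {\it SIAM J. Discrete Math.} {\bf 9} (1996) 201--209.

\bibitem{ES} T.~Etzion and M.~Schwartz. Perfect constant-weight codes. {\it IEEE Trans. Inform. Theory} {\bf 50} (2004) 2156--2165.

\bibitem{Gor} D.~M. Gordon. Perfect single error-correcting codes in the Johnson scheme. {\it IEEE Trans. Inform. Theory} {\bf 52} (2006) 4670--4672.

\bibitem{Ham} P.~Hammond. On the non-existence of perfect and nearly perfect codes. {\it Discrete Math.} {\bf 39} (1982) 105--109.

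\bibitem{Hong} Y.~Hong. On the nonexistence of unknown perfect 6- and 8-codes in Hamming schemes $H(n,q)$ with $q$ arbitrary. {\it Osaka J. Math.} {\bf 21} (1984) 687--700.

\bibitem{Lau} M.~Laurent. Linear forms in two logarithms and interpolation determinants II. {\it Acta Arith.} {\bf 133} (2008) 325--348.

\bibitem{Mar} W.~J. Martin. {\it Completely Regular Subsets}. Ph.D. thesis, University of Waterloo, 1992.

\bibitem{Roos} C.~Roos. A note on the existence of perfect constant weight codes. {\it Discrete Math.} {\bf 47} (1983) 121--123.

\bibitem{RS} J.~B. Rosser and L.~Schoenfeld. Approximate formulas for some functions of prime numbers. {\it Illinois J. Math.} {\bf 6} (1962) 64--94.

\bibitem{Ter} P.~Terwilliger. Leonard pairs and the $q$-Racah polynomials. {\it Linear Algebra Appl.} {\bf 387} (2004) 235--276.

\end{thebibliography}

\end{document}
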